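\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pre}[1]{\|#1\|_{\mathrm{pre}}}
\newcommand{\trn}[1]{\|#1\|_{\mathrm{tr}}}
\newcommand{\opn}[1]{\|#1\|_{\mathrm{op}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

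\begin{document}

\title{Polynomial-Time Learning of Depth-Two Threshold Circuits and Agnostic Halfspaces from Quantum Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
DNF formulas are learnable in polynomial time from uniform quantum examples, whereas constant-depth threshold circuits are not, under standard lattice assumptions. The case of depth two, the class $\mathsf{TC}^0_2$, has remained open. We give a polynomial-time algorithm for it. The bottom gates may have arbitrary real weights, so the algorithm learns intersections of $k$ halfspaces over $\{-1,1\}^n$ in time $\poly(n,k,1/\varepsilon)$. Given quantum examples of an arbitrary Boolean function, it also comes within $\varepsilon$ of the error of the best halfspace in time $\poly(n,1/\varepsilon)$. Both results hold for a broad class of unknown distributions, including all product distributions and Markov chains. Furthermore, if learning parity with noise is hard, the agnostic guarantee is impossible from classical random examples, and also from quantum examples whose labels are themselves in superposition. Together these results answer the question of whether halfspaces can be learned agnostically and efficiently from quantum examples.
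\end{abstract}

\section{Introduction}

Many classifiers in common use are built from linear threshold gates. A single gate can be fitted to noiseless data by linear programming. Once several gates are combined, or once the labels are allowed to disagree with the model, the known learning algorithms become superpolynomial, even for uniformly distributed inputs. It is therefore natural to ask whether a richer form of data helps. Bshouty and Jackson (1999) introduced quantum examples and showed that they make DNF formulas learnable in polynomial time. Their algorithm looks for large Fourier coefficients, as do most of its successors. Much less is known about threshold gates, whose Fourier spectra can be widely spread.

In this paper we consider \emph{depth-two threshold circuits} on $\X=\{-1,1\}^n$:
\begin{equation}\label{model}
f(x)=\sgn\Big(\sum_{j=1}^k c_jh_j(x)-\theta\Big),\qquad h_j(x)=\sgn(w_j\T x-\theta_j).
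\end{equation}
Here $\sgn(0)=1$, the weights $w_j\in\R^n$ and all thresholds are arbitrary, and the $c_j$ are integers. We call $W=\sum_j|c_j|$ the \emph{top weight}. An intersection of $k$ halfspaces has $W=k$. Every circuit in $\mathsf{TC}^0_2$, the class of polynomial-size depth-two circuits of majority gates, has $W=\poly(n)$. The learner receives copies of the \emph{quantum example}
\begin{equation}\label{example}
\sum_{x\in\X}\sqrt{D(x)}\,\ket{x}\ket{f(x)},
\end{equation}
where $D$ is a distribution on $\X$, and cannot query $f$. Our goal is to show that for uniform $D$, and for many other $D$, one can predict $f$ with error $\varepsilon$ in time $\poly(n,W,1/\varepsilon)$. When $f$ is arbitrary and \eqref{model} is mis-specified, the same procedure competes with the best halfspace.

The procedure never estimates the vectors $w_j$. It fits $f$ by least squares in a much larger model, and stops when the residual is nearly uncorrelated with every halfspace. This stopping condition can be certified because a halfspace is simple with respect to each split of the coordinates into a prefix and a suffix, whatever its weights are. The circuit \eqref{model} itself need not be simple in this sense.

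\subsection{Overview of Related Work}

With uniform random examples, Klivans, O'Donnell and Servedio (2004) learned any function of $k$ halfspaces in time $n^{O(k^2/\varepsilon^2)}$. For intersections, Kane (2014) improved this to $n^{O(\log k/\varepsilon^2)}$. Kalai, Klivans, Mansour and Servedio (2008) learned halfspaces agnostically in time $n^{\poly(1/\varepsilon)}$, and related the problem to learning parity with noise (LPN). With membership queries, Gopalan, Klivans and Meka (2012) approximated halfspaces by read-once branching programs and learned functions of $k$ halfspaces in time $(n/\varepsilon)^{O(k)}$. Diakonikolas et al.\ (2024) gave an agnostic query algorithm for Gaussian inputs with running time $\poly(n)2^{\poly(1/\varepsilon)}$. Without assumptions on $D$, Alman, Patel and Servedio (2026) obtain subexponential time for a fixed number of halfspaces.

The quantum DNF algorithm is based on the harmonic sieve of Jackson (1997), and was extended to product distributions by Kanade, Rocchetto and Severini (2019). Following a challenge of Aaronson (2005), Arunachalam, Grilo and Sundaram (2021) asked whether it extends to $\mathsf{TC}^0_2$. Under lattice assumptions they ruled out distribution-free learning of $\mathsf{TC}^0_2$, and learning of $\mathsf{TC}^0$ under the uniform distribution. This leaves $\mathsf{TC}^0_2$ under the uniform distribution. Arunachalam, Dutt, Gheorghiu and de Oliveira (2025) learned circuits with one threshold gate on top of two layers of AND and OR gates, in quasi-polynomial time. Krivcenko, Nguyen and de Wolf (2026) reduced the cost of learning a single noiseless halfspace. Efficient agnostic learning of halfspaces from quantum examples with uniform marginal is Open Problem 17 in the survey of Chatterjee (2026). We know of no earlier polynomial-time algorithm for either problem in this model.

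Our proof combines several known tools. Algorithm \ref{alg:screen} is a version of the matrix product state tomography of Cramer et al.\ (2010), which Bakshi et al.\ (2025) showed to be agnostic. See Arunachalam and Dutt (2026) and Cedillo Vayson de Pradenne and Cotler (2026) for later developments. Arunachalam et al.\ (2025) considered applying it to the target function, and observed that the required bond dimension can be exponential already for DNF formulas. We apply it to residuals, and analyze it in the trace norm. The outer loop is the boosting scheme of Feldman (2010), Kalai and Kanade (2009), and Trevisan, Tulsiani and Vadhan (2009). Its use of the sign of the current fit as an extra test function also appears, as calibration, in Gopalan et al.\ (2023). The logarithmic factorization norm of triangular matrices goes back to Kwapie\'n and Pe\l czy\'nski (1970). The low communication complexity of threshold gates underlies the circuit lower bounds of Nisan (1993).

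\subsection{Organization}

Section \ref{sec:main} states our results. We describe a screening procedure in Section \ref{sec:screen}, and the learning algorithm together with a complementary hardness result in Section \ref{sec:fit}. The main theorem is proved in Section \ref{sec:proof}, and Section \ref{sec:disc} lists some remaining questions. The other proofs are in the appendices.

\section{Main Results}\label{sec:main}

We first introduce the two norms in which our guarantees are expressed. We then present the screening procedure and the learning algorithm built on it.

\subsection{Preliminaries and Notation}

We identify functions on $\X$ with vectors in $\R^{\X}$. Products, quotients, square roots and absolute values of vectors are taken pointwise. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the unnormalized Euclidean inner product and norm, and $\opn\cdot$ and $\trn\cdot$ for the operator and trace norms. Outside Appendix \ref{app:lower}, $\E$ is expectation over $x\sim D$. Let $\err(g)=\Pr_{x\sim D}(g(x)\ne f(x))$ and $\clip(a)=\max(-1,\min(1,a))$.

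We allow arbitrary one- and two-qubit gates, and treat linear algebra on matrices of polynomial size as exact. Rounding to polynomially many bits changes the probabilities and output vectors below by exponentially small amounts, which the slack in our inequalities absorbs. The hypothesis is then a classical circuit that uses exact rational arithmetic.

For $v\in\R^\X$ and $1\le t\le n$, let $v^{(t)}$ be the matrix with entries $v(x)$, rows indexed by $(x_1,\dots,x_t)$, and columns indexed by $(x_{t+1},\dots,x_n)$. The factorization norm $\gamma_2(A)$ of a real matrix is the infimum of $\max_a\|\alpha_a\|\max_b\|\beta_b\|$ over all representations $A_{ab}=\ip{\alpha_a}{\beta_b}$.

\begin{definition}[Prefix Norms]
For $g,v\in\R^\X$ let
\[
\pre g=\max_{1\le t\le n}\gamma_2(g^{(t)}),\qquad N(v)=\max_{1\le t\le n}\trn{v^{(t)}}.
\]
\end{definition}

The first norm measures the complexity of a predictor, and $N(\sqrt D)$ measures that of a distribution. Note that $\pre g\ge\max_x|g(x)|$ and $N(\sqrt D)\ge1$. The next lemma shows that both are small in the cases of interest.

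\begin{lemma}\label{lem:norms}
\begin{itemize}
\item[i.] $\pre\cdot$ is a norm, $\pre{gg'}\le\pre g\pre{g'}$, and $N(gv)\le\pre g\,N(v)$.
\item[ii.] Let $g(x)=\varphi(w\T x)$, where $w\in\R^n$ and $\varphi:\R\to\R$ has total variation $V$. Then $\pre g\le\sup|\varphi|+(n+2)V$. In particular every halfspace has $\pre g\le 2n+5$.
\item[iii.] Every $\pm1$-valued function of $c$ halfspaces has $\pre g\le(2n+6)^c$. Every $\pm1$-valued branching program of width $\ell$ that reads $x_1,\dots,x_n$ once, in this order, has $\pre g\le\sqrt\ell$.
\item[iv.] $N(\sqrt D)$ equals $1$ for product distributions. It is at most $2^{\ell/2}$ for Markov chains of order $\ell$, and at most $\sqrt{n+1}$ for exchangeable distributions.
\end{itemize}
\end{lemma}

We say that a procedure \emph{prepares} a vector $v\in\R^\X$ with $\|v\|\le1$ if it reports success with probability $\|v\|^2$, and in that case outputs the state $v/\|v\|$. The following observation is the only place where we use the superposition in \eqref{example}.

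\begin{lemma}\label{lem:prep}
Let $\rho:\X\times\{-1,1\}\to[-1,1]$ be given by a classical circuit. From one copy of \eqref{example} one can prepare the vector $x\mapsto\rho(x,f(x))\sqrt{D(x)/2}$, in time polynomial in $n$ and the size of the circuit.
\end{lemma}

In particular we can prepare $\sqrt{D/2}$. For any explicit $F:\X\to[-1,1]$ we can also prepare the weighted residual $(f-F)\sqrt{D/8}$.

\subsection{Sequential Screening}\label{sec:screen}

Suppose we can prepare $v$. We would like either to find an explicit vector correlated with $v$, or to certify that no vector with small $N(\cdot)$ is correlated with it. The following procedure reads the coordinates one at a time, and discards all directions whose singular values fall below a threshold.

\medskip
\begin{algorithm}[H]\label{alg:screen}
\caption{Sequential Screening}
\textbf{input:} a procedure preparing $v$; a threshold $\tau\in(0,1)$.

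Set $d_0=1$ and $U_0=(1)$. For $t=1,\dots,n$:
\begin{enumerate}
\item Let $A_t=(U_{t-1}\otimes I_2)\T v^{(t)}$ and $R_t=A_tA_t\T$. Compute a real symmetric estimate $\widehat R_t$ of $R_t$ with $\opn{\widehat R_t-R_t}\le\tau^2/4$.
\item Let the $d_t$ columns of $Q_t$ be an orthonormal basis of the span of the eigenvectors of $\widehat R_t$ with eigenvalue above $\tau^2/2$. If $d_t=0$, output $e=0$ and stop.
\item Set $U_t=(U_{t-1}\otimes I_2)Q_t$, stored as the list $Q_1,\dots,Q_t$.
\end{enumerate}
Output $e=U_n$.
\end{algorithm}
\medskip

The matrix $A_t$ is exponentially wide and is never formed. Only the small matrix $R_t$ is estimated.

\begin{proposition}\label{prop:screen}
Algorithm \ref{alg:screen} can be implemented with $\poly(n,1/\tau,\log(1/\delta))$ preparations of $v$ and as many further operations. With probability at least $1-\delta$, its output $e$ is either $0$ or a unit vector with $|\ip ve|\ge\tau/2$, and
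\begin{equation}\label{screen}
\big|\ip{v-\ip ve e}{z}\big|\le n\tau N(z)\qquad\text{for all }z\in\R^\X.
\end{equation}
Any entry $e(x)$ can be computed classically in time $\poly(n,1/\tau)$.
\end{proposition}

The proof is given in Appendix \ref{app:screen}. No assumption on the structure of $v$ is needed.

\subsection{Residual Fitting with General $D$}\label{sec:fit}

We now allow $f:\X\to\{-1,1\}$ to be arbitrary and $D$ to be unknown, subject to one condition.

\begin{assumption}[Bounded Prefix Complexity]\label{ass}
$N(\sqrt D)\le M$ for a known $M\ge1$.
\end{assumption}

The uniform distribution satisfies this with $M=1$. Given an accuracy $\eta\in(0,1)$, put
\[
\tau=\frac{\eta}{3nM},\qquad B=\frac{10}{\tau},\qquad \kappa=\frac{\tau^2}{10},\qquad \zeta=\frac{\tau^2}{200},\qquad \tau_0=\frac{\zeta^2}{3nM}.
\]

\begin{algorithm}[H]\label{alg:fit}
\caption{Residual Fitting}
\textbf{input:} copies of \eqref{example}; parameters $M$ and $\eta$.

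Run Algorithm \ref{alg:screen} on $\sqrt{D/2}$ with threshold $\tau_0$. Call the output $e_0$ and set $s=|e_0|$.

Set $F=0$ and repeat:
\begin{enumerate}
\item Run Algorithm \ref{alg:screen} on $(f-F)\sqrt{D/8}$ with threshold $\tau$, obtaining $e$. Let $u=\clip(e/(Bs))$, with $u(x)=0$ where $s(x)=0$.
\item From measured examples, estimate $\E[(f-F)u]$ and $\E[(f-F)\sgn F]$ to within $\kappa/4$.
\item If both estimates are below $3\kappa/4$ in absolute value, output $F$ and $h=\sgn F$, and stop.
\item Otherwise choose $u'\in\{\pm u,\pm\sgn F\}$ whose estimate is at least $3\kappa/4$, and replace $F$ by $\clip(F+\kappa u'/2)$.
\end{enumerate}
\end{algorithm}
\medskip

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold, and let $f:\X\to\{-1,1\}$ be arbitrary. Algorithm \ref{alg:fit} can be implemented in time $\poly(n,M,1/\eta,\log(1/\delta))$ so that, with probability at least $1-\delta$, both of the following hold.
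\begin{itemize}
\item[i.] For every $g:\X\to\{-1,1\}$,
\[
\err(h)\le\err(g)+\eta\pre g .
\]
\item[ii.] For every $g:\X\to\R$,
\[
\err(h)\le2\,\E(1-fg)_++\eta\pre g .
\]
\end{itemize}
\end{theorem}

The two problems from the introduction are special cases.

\begin{corollary}\label{cor}
Under Assumption \ref{ass}, the following can be done from quantum examples with probability at least $1-\delta$.
\begin{itemize}
\item[i.] Every circuit \eqref{model} of top weight at most $W$ can be learned to error $\varepsilon$ in time $\poly(n,W,M,1/\varepsilon,\log(1/\delta))$. In particular, $\mathsf{TC}^0_2$ and intersections of polynomially many halfspaces are learnable in polynomial time under the uniform distribution.
\item[ii.] For every $f$, one can find $h$ with $\err(h)\le\min_g\err(g)+\varepsilon$, the minimum being over all halfspaces $g$, in time $\poly(n,M,1/\varepsilon,\log(1/\delta))$.
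\end{itemize}
\end{corollary}

\begin{proof}
For i., we may take $\theta$ to be an integer in $[-W,W+1]$ without changing $f$. Then $g=2(\sum_jc_jh_j-\theta)+1$ satisfies $fg\ge1$. By Lemma \ref{lem:norms}, $\pre g\le4W(n+3)+1$. Apply Theorem \ref{main} ii.\ with $\eta=\varepsilon/(4W(n+3)+1)$. For ii., apply Theorem \ref{main} i.\ with $\eta=\varepsilon/(2n+5)$.
\end{proof}

\begin{remark}
Theorem \ref{main} covers the other functions in Lemma \ref{lem:norms} as well. Functions of any fixed number of halfspaces, and ordered read-once branching programs of polynomial width, are agnostically learnable in polynomial time. So are $\pm1$-valued single-index functions $\varphi(w\T x)$ whose unknown link changes sign polynomially often. Majorities of polynomially many functions of these kinds are learnable in the noiseless case. The algorithm measures each example separately, and never holds two examples at once.
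\end{remark}

\subsubsection{Classical Examples and Random Labels}

Corollary \ref{cor} ii.\ uses two features of \eqref{example}: the inputs are in superposition, and each input has one label. In the agnostic model of Arunachalam and de Wolf (2018), the second feature is dropped. The learner receives
\begin{equation}\label{qaex}
\sum_{x,y}\sqrt{P(x,y)}\,\ket x\ket y
\end{equation}
for an arbitrary distribution $P$ on $\X\times\{-1,1\}$. Caro et al.\ (2024) discuss the difficulty of using such states. We show that neither feature can be removed.

The \emph{decisional LPN problem} with noise rate $p\in(0,1/2)$ is to distinguish two sources of classical samples $(x,b)$ with $x$ uniform. In the first, $b$ equals $\chi_S(x)=\prod_{i\in S}x_i$ flipped independently with probability $p$, for a secret set $S$. In the second, $b$ is uniform and independent of $x$.

\begin{proposition}\label{prop:lower}
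Suppose a quantum algorithm runs in time $\poly(n,1/\varepsilon)$ and, with probability at least $2/3$, outputs a Boolean circuit whose error exceeds that of the best halfspace by at most $\varepsilon$. Suppose it does so in one of the following settings:
\begin{itemize}
\item[i.] from copies of \eqref{qaex}, for every $P$ with uniform marginal on $\X$;
\item[ii.] from classical examples $(x,f(x))$ with $x$ uniform, for every $f:\X\to\{-1,1\}$.
\end{itemize}
Then decisional LPN with any constant noise rate can be solved in quantum polynomial time.
\end{proposition}

Thus, if LPN is hard, efficient agnostic learning of halfspaces from uniform quantum examples is possible when the labels are given by a function, and impossible for general label distributions. By part ii., the advantage in Corollary \ref{cor} ii.\ comes from the quantum data, and not from quantum computation alone.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

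We allow at most $\lfloor4/\kappa^2\rfloor+1$ rounds. Each call to Algorithm \ref{alg:screen} and each estimate in step 2 is given a failure probability small enough that the total is at most $\delta$. By Proposition \ref{prop:screen} and Hoeffding's inequality this has polynomial cost. We work on the event that none of them fails.

\subsection{Verifying That a Nonzero Output Is Useful}

First we show that $s$ approximates $\sqrt D$. Apply \eqref{screen} with $v=\sqrt{D/2}$, $z=\sqrt D$ and threshold $\tau_0$. This gives
\[
1-\ip{e_0}{\sqrt D}^2\le\sqrt2\,n\tau_0M=\sqrt2\,\zeta^2/3 .
\]
Hence $e_0\neq0$, so $s$ is a unit vector. Since $\ip s{\sqrt D}\ge|\ip{e_0}{\sqrt D}|\ge\ip{e_0}{\sqrt D}^2$, we obtain
\begin{equation}\label{sclose}
\|s-\sqrt D\|^2\le2\big(1-\ip{e_0}{\sqrt D}^2\big)\le\zeta^2 .
\end{equation}

The vector $e$ in step 1 is correlated with the weighted residual. To use it in the fit we must divide by $\sqrt D$, which is unknown and may be very small. The next lemma shows that dividing by $s$ and clipping is enough.

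\begin{lemma}\label{lem:useful}
If $e\ne0$ in step 1, then $|\E[(f-F)u]|\ge\kappa$.
\end{lemma}

\begin{proof}
Let $r=(f-F)\sqrt D$. Then $|r|\le2\sqrt D$ pointwise, and Proposition \ref{prop:screen} gives $|\ip re|\ge\sqrt8\,\tau/2=\sqrt2\,\tau$.

Let $G=\{x:|e(x)|>Bs(x)\}$. Outside $G$ we have $e=Bus$, and on $G$ we have $|e-Bus|\le|e|$. Also $\|s\one_G\|\le\|e\|/B=1/B$. By \eqref{sclose} it follows that $\|r\one_G\|\le2(1/B+\zeta)$. The Cauchy--Schwarz inequality now yields
\[
|\ip r{e-Bus}|\le 2/B+2\zeta,\qquad |\ip r{Bu(s-\sqrt D)}|\le2B\zeta .
\]
Since $\ip r{u\sqrt D}=\E[(f-F)u]$, we conclude that
\[
B\,|\E[(f-F)u]|\ge\sqrt2\,\tau-\frac\tau5-\frac{\tau^2}{100}-\frac\tau{10}\ge\tau .
\]
Finally, $\tau/B=\kappa$.
\end{proof}

\subsection{Verifying Termination}

In step 4 we have $\E[(f-F)u']\ge\kappa/2$ and $|u'|\le1$. Clipping cannot increase the distance to $f(x)\in\{-1,1\}$. The updated fit $F'$ therefore satisfies
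\[
\E(f-F')^2\le\E(f-F)^2-\kappa\,\E[(f-F)u']+\frac{\kappa^2}4\le\E(f-F)^2-\frac{\kappa^2}4 .
\]
The squared loss starts at $1$ and is nonnegative. So there are at most $4/\kappa^2$ updates, and the algorithm stops within the allotted rounds.

Each update appends to the circuit for $F$ one evaluation of $e$ and $s$, and a constant number of arithmetic operations. The circuit thus has polynomial size throughout. By Lemma \ref{lem:prep}, every round takes polynomial time.

\subsection{Verifying the Error Bounds}

When the algorithm stops, both correlations in step 2 are below $\kappa$ in absolute value. Since $\kappa\le\eta$,
\begin{equation}\label{calib}
|\E[(f-F)h]|\le\eta .
\end{equation}
Lemma \ref{lem:useful} shows that $e=0$ in the last round. Apply \eqref{screen} with $v=(f-F)\sqrt{D/8}$ and $z=g\sqrt D$. By Lemma \ref{lem:norms} i.\ and Assumption \ref{ass}, $N(z)\le M\pre g$. Hence, for every $g:\X\to\R$,
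\begin{equation}\label{orth}
|\E[(f-F)g]|\le\sqrt8\,n\tau M\pre g\le\eta\pre g .
\end{equation}

For part i., let $g$ be $\pm1$-valued. We have $Fh=|F|\ge Fg$. By \eqref{calib} and \eqref{orth},
\[
\E[fh]\ge\E[Fh]-\eta\ge\E[Fg]-\eta\ge\E[fg]-\eta-\eta\pre g .
\]
Now use $\err(g)=(1-\E[fg])/2$, the same identity for $h$, and $\pre g\ge1$.

For part ii., note that $f-F=f\,|f-F|$, because $|F|\le1$. Therefore
\[
|f-F|=(f-F)g+|f-F|(1-fg)\le(f-F)g+2(1-fg)_+ .
\]
Wherever $h\ne f$ we have $|f-F|\ge1$. Taking expectations and using \eqref{orth} completes the proof. \qed

\section{Discussion}\label{sec:disc}

We have shown that quantum examples make depth-two threshold circuits of polynomial top weight learnable in polynomial time, under the uniform distribution and under every distribution with polynomially bounded $N(\sqrt D)$. The same algorithm learns halfspaces agnostically. Some condition on $D$ is needed, by the distribution-free hardness result of Arunachalam, Grilo and Sundaram (2021).

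Our running time is polynomial in the top weight $W$, not in $\log W$. It therefore does not cover depth-two circuits with unrestricted weights in both layers. As Arunachalam et al.\ (2025) point out, an efficient learner for that class would imply new circuit lower bounds. For polynomial top weight, exponential lower bounds are known (Hajnal et al., 1993; Nisan, 1993), so our result meets no such obstacle.

The prefix norms refer to a fixed order of the coordinates. The order is irrelevant for halfspaces and product distributions, but it matters for branching programs and Markov chains. It would be interesting to handle an unknown order. Finally, we have made no attempt to optimize the exponents in the running time, and they are large.

\appendix

\section{Auxiliary Lemmas}

We record two standard facts. Here $\circ$ denotes the entrywise product.

\begin{lemma}\label{lem:gamma}
$\gamma_2$ is a norm, $\gamma_2(A\circ A')\le\gamma_2(A)\gamma_2(A')$, and $\trn{A\circ A'}\le\gamma_2(A)\trn{A'}$.
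\end{lemma}

\begin{proof}
For the triangle inequality, rescale each factorization so that its two maxima are equal, and concatenate the vectors. For the second claim, take tensor products of the vectors.

For the third claim, the singular value decomposition reduces us to $A'=pq\T$ with unit vectors $p,q$. Write $A=YZ\T$, where $Y$ has rows $\alpha_a$ and $Z$ has rows $\beta_b$. Then $A\circ A'=(\mathrm{diag}(p)Y)(\mathrm{diag}(q)Z)\T$. Its trace norm is at most the product of the Frobenius norms of the two factors, which is at most $\max_a\|\alpha_a\|\max_b\|\beta_b\|$.
\end{proof}

\begin{lemma}[Gentle measurement; see Winter, 1999]\label{lem:gentle}
For a density matrix $\omega$ and an orthogonal projection $\Pi$, we have $\trn{\omega-\Pi\omega\Pi}\le2\sqrt{1-\tr(\Pi\omega)}$.
\end{lemma}

\section{Preliminary Results}

\begin{proof}[Proof of Lemma \ref{lem:norms}]
Part i.\ is Lemma \ref{lem:gamma} applied for each $t$.

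For part ii., first consider $\one\{w\T x\ge\theta\}$ and fix $t$. This function equals $\one\{a\ge b\}$, where $a=\sum_{i\le t}w_ix_i$ depends only on the row and $b=\theta-\sum_{i>t}w_ix_i$ only on the column. Let $\mathcal A$ be the set of values taken by $a$. Let $\alpha$ and $\beta$ count the elements of $\mathcal A$ that are smaller than $a$ and $b$, respectively. Then $a<b$ if and only if $\alpha<\beta$, and both counts are integers with at most $t+1$ binary digits. Splitting according to the most significant digit at which they differ,
\[
\one\{\alpha<\beta\}=\sum_{j=0}^t\one\big\{\lfloor\alpha/2^{j+1}\rfloor=\lfloor\beta/2^{j+1}\rfloor\big\}\,\one\{\alpha_j=0\}\,\one\{\beta_j=1\},
\]
where $\alpha_j,\beta_j$ are the digits of weight $2^j$. Each summand is the inner product of a vector depending on the row and a vector depending on the column, each of which is zero or a standard basis vector. So each summand has $\gamma_2\le1$, and $\pre{\one\{w\T x\ge\theta\}}\le n+2$.

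Now let $z_1<\dots<z_m$ be the values of $w\T x$ on $\X$. Then
\[
\varphi(w\T x)=\varphi(z_1)+\sum_{j=2}^m\big(\varphi(z_j)-\varphi(z_{j-1})\big)\one\{w\T x\ge z_j\},
\]
and the triangle inequality gives the claim. For a halfspace, $\sup|\varphi|=1$ and $V=2$.

For part iii., a $\pm1$-valued function of $h_1,\dots,h_c$ can be written as $\sum_{J}a_J\prod_{j\in J}h_j$ with $|a_J|\le1$. By parts i.\ and ii., its norm is at most $\sum_J(2n+5)^{|J|}=(2n+6)^c$. For a branching program, assign to a prefix the indicator vector of the state it reaches. Assign to a suffix the vector of outputs obtained from each of the $\ell$ states. These vectors have norms $1$ and at most $\sqrt\ell$.

For part iv., the matrix $(\sqrt D)^{(t)}$ has Frobenius norm $1$, so its trace norm is at most the square root of its rank. The rank is $1$ for a product distribution. For a Markov chain of order $\ell$, each row is determined up to a scalar by the last $\ell$ coordinates of the prefix, so the rank is at most $2^\ell$. For an exchangeable distribution, each row is determined by the sum of the prefix, so the rank is at most $n+1$.
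\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prep}]
Compute $\rho=\rho(x,y)$ reversibly from the input and label registers. Rotate a fresh qubit to $\rho\ket0+\sqrt{1-\rho^2}\ket1$, and uncompute $\rho$. Measure the fresh qubit in the standard basis, and measure the label in the basis $\ket\pm=(\ket{1}\pm\ket{-1})/\sqrt2$. Report success if the outcomes are $0$ and $+$. Both labels have inner product $1/\sqrt2$ with $\ket+$. The unnormalized state that remains is therefore $\sum_x\rho(x,f(x))\sqrt{D(x)/2}\,\ket x$.
\end{proof}

\section{Sequential Screening}\label{app:screen}

\begin{proof}[Proof of Proposition \ref{prop:screen}]
We first assume that all estimates have the stated accuracy, and afterwards explain how to obtain them.

\emph{Dimensions.} Each $U_t$ has orthonormal columns, so $\tr R_t\le\|v\|^2\le1$. Every column $q$ of $Q_t$ satisfies $q\T R_tq>\tau^2/2-\tau^2/4=\tau^2/4$. Hence $d_t\le4/\tau^2$.

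For $t=n$, the matrix $A_n$ has a single column, so $R_n$ has rank at most one. By Weyl's inequality, the second eigenvalue of $\widehat R_n$ is at most $\tau^2/4$, and so $d_n\le1$. If $d_n=1$, then $e=U_n$ is a unit vector and $\ip ve^2=Q_n\T R_nQ_n>\tau^2/4$.

Let $Q_t[b]$ be the $d_{t-1}\times d_t$ block of $Q_t$ corresponding to $x_t=b$. Then $e(x)=Q_1[x_1]\cdots Q_n[x_n]$, which can be computed in polynomial time.

\emph{The bound \eqref{screen}.} Let $P_t=U_tU_t\T\otimes I_{2^{n-t}}$. If the algorithm stops early, set $P_t=0$ from that step on. Then $P_0=I$ and $P_nv=\ip vee$. For each step $t$ that is executed,
\[
\big((P_{t-1}-P_t)v\big)^{(t)}=(U_{t-1}\otimes I_2)\,C_tA_t,\qquad C_t=I-Q_tQ_t\T .
\]
The discarded eigenvalues of $\widehat R_t$ lie in $[-\tau^2/4,\tau^2/2]$. Consequently
\[
\opn{C_tA_t}^2=\opn{C_tR_tC_t}\le\tau^2/2+\tau^2/4\le\tau^2 .
\]
By the duality of the operator and trace norms,
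\[
|\ip{(P_{t-1}-P_t)v}z|\le\tau\trn{z^{(t)}}\le\tau N(z).
\]
Summing over $t$ gives \eqref{screen}.

\emph{Estimating $R_t$.} We use a memory register of $O(\log(2/\tau))$ qubits, which initially holds the one-dimensional space $\R^{d_0}$. Prepare $v$. For $j=1,\dots,t-1$, the memory and the $j$th input qubit together carry $\R^{d_{j-1}}\otimes\R^2$. Apply to them an orthogonal transformation that maps the columns of $Q_j$ to the first $d_j$ basis states of the memory, with the input qubit in a fixed state. Then test whether the system lies in the span of these states. The transformation acts on a space of dimension $O(\tau^{-2})$, so it needs $\poly(1/\tau)$ gates. When the test succeeds, the unnormalized state is multiplied by $Q_j\T$.

If the preparation and all tests succeed, the unnormalized state is $A_t$. Its rows correspond to the memory and the $t$th qubit. Finally, test these two registers against a real unit vector $q$. The probability that every step succeeds is exactly $\|A_t\T q\|^2=q\T R_tq$.

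Taking $q$ to be a standard basis vector gives a diagonal entry of $R_t$. Taking $q$ to be the normalized sum and difference of two basis vectors gives an off-diagonal entry, as half the difference of the two probabilities. The matrix $R_t$ has at most $8/\tau^2$ rows, so entrywise accuracy $\tau^4/32$ gives accuracy $\tau^2/4$ in the operator norm. By Hoeffding's inequality and a union bound, $O(\tau^{-8}\log(2n/(\tau\delta)))$ trials per probability suffice for all steps.

If an estimate fails and we find $d_t>4/\tau^2$ or $d_n>1$, we output $0$. The running time is then polynomial in every case.
\end{proof}

\section{Lower Bound}\label{app:lower}

The idea is to choose label amplitudes whose averages carry no information, although the label probabilities do. The resulting states can be simulated from classical samples. We compare moments on tuples of distinct points, as in the analysis of pseudorandom states by Ji, Liu and Song (2018) and Brakerski and Shmueli (2019). The passage from parities to halfspaces follows Kalai et al.\ (2008).

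Let $\Theta$ be a random angle with
\[
(\cos\Theta,\sin\Theta)=
\begin{cases}(24/25,\ 7/25)&\text{with probability }15/22,\\ (4/5,\ -3/5)&\text{with probability }7/22.\end{cases}
\]
Then $\E\sin\Theta=0$, $m:=\E\cos\Theta=10/11$, and $\lambda:=\E\sin2\Theta=84/1375>0$.

Fix $\phi:\X\to[-1,1]$. Independently for each $x$, draw a sign $b(x)$ with mean $\phi(x)$ and an independent copy $\Theta(x)$ of $\Theta$. Put $\vartheta(x)=b(x)\Theta(x)$ and
\[
\psi=2^{-n/2}\sum_x\ket x\big(\cos\vartheta(x)\ket++\sin\vartheta(x)\ket-\big).
\]
Since $|\sin\vartheta|\le\cos\vartheta$, all amplitudes of $\psi$ in the standard basis are nonnegative. Thus $\psi$ is the state \eqref{qaex} for a distribution $P_\vartheta$ with uniform marginal. Its conditional label mean is $\sin2\vartheta(x)$, which has expectation $\lambda\phi(x)$. Let $\omega=\E[(\psi\psi\T)^{\otimes T}]$.

\begin{lemma}\label{lem:sim}
Let $K=10^{12}T^2$ and suppose $K^2\le2^n/1000$. Suppose we are given $K$ independent classical samples $(x,b)$, with $x$ uniform and $\E[b\mid x]=\phi(x)$. Then in time $\poly(n,T)$ we can produce a state whose average is within $0.02$ of $\omega$ in the trace norm.
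\end{lemma}

\begin{proof}
Write $\psi=a+\xi$, where $a=m2^{-n/2}\sum_x\ket x\ket+$. The blocks $\xi(x)\in\R^2$ are independent and have mean zero.

With probability at least $0.999$ the sampled points are distinct, and we condition on this. They then form a uniformly random $K$-subset $\mathcal S$ of $\X$. We may regard their labels as the values $b(x)$ for $x\in\mathcal S$, with $\mathcal S$ independent of $\vartheta$. Drawing $\Theta(x)$ for these points, we obtain an explicit description of
\[
\widetilde\psi=a+\sqrt{2^n/K}\,\one_{\mathcal S}\,\xi .
\]
A direct calculation gives $\|\widetilde\psi\|^2=1+Y$, where
\[
Y=-2m\big(1-\sqrt{K/2^n}\big)\frac1K\sum_{x\in\mathcal S}\big(\cos\Theta(x)-m\big).
\]
Thus $Y$ is an average of $K$ independent centered variables, each bounded by $1/5$ in absolute value.

The vector $\widetilde\psi$ is a linear combination of $K+1$ product states, with coefficients of total absolute value at most $1+\sqrt K$. The linear combination of unitaries method (Childs and Wiebe, 2012) therefore prepares $\widetilde\psi/\|\widetilde\psi\|$ with heralded success probability $\Omega(1/K)$. By repetition we obtain $T$ copies in polynomial time, except with probability $0.001$.

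Let $\omega'$ be the average state of these $T$ copies. Let $\widetilde\omega=\E[(\widetilde\psi\widetilde\psi\T)^{\otimes T}]$ and $\beta=T/\sqrt K=10^{-6}$. By the Cauchy--Schwarz inequality and Hoeffding's lemma,
\begin{equation}\label{normalize}
\trn{\omega'-\widetilde\omega}\le\E\big|1-(1+Y)^T\big|\le\E\big[T|Y|e^{T|Y|}\big]\le\beta\big(2e^{2\beta^2}\big)^{1/2}\le2\beta .
\end{equation}

Let $\Pi$ project onto the basis states whose $T$ input points are distinct. Expand $\Pi\psi^{\otimes T}=\sum_{\ell=0}^TZ_\ell$, where $Z_\ell$ collects the terms with exactly $\ell$ factors $\xi$. Define $\widetilde Z_\ell$ from $\widetilde\psi$ in the same way.

An entry of $Z_\ell Z_{\ell'}\T$ is a sum of terms, each involving $\xi$ at $\ell$ distinct points on the left and at $\ell'$ distinct points on the right. Such a term has expectation zero unless the two sets of points coincide. When they coincide, passing from $\psi$ to $\widetilde\psi$ multiplies the expectation by
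\[
c_\ell=\Big(\frac{2^n}K\Big)^\ell\Pr(\ell\text{ given points lie in }\mathcal S)=\prod_{i=0}^{\ell-1}\frac{1-i/K}{1-i/2^n}\in[1-\beta^2,1].
\]
Hence $\Pi\omega\Pi=\sum_\ell\E[Z_\ell Z_\ell\T]$ and $\Pi\widetilde\omega\Pi=\sum_\ell c_\ell\E[Z_\ell Z_\ell\T]$. The summands are positive semidefinite, so $\trn{\Pi\widetilde\omega\Pi-\Pi\omega\Pi}\le\beta^2$. Together with \eqref{normalize}, this gives $\trn{\Pi\omega'\Pi-\Pi\omega\Pi}\le3\beta$.

The marginal of $P_\vartheta$ is uniform, so $\tr(\Pi\omega)\ge1-T^2/2^n\ge1-\beta^2$. It follows that $\tr(\Pi\omega')\ge1-4\beta$. Applying Lemma \ref{lem:gentle} to $\omega$ and to $\omega'$, we get
\[
\trn{\omega'-\omega}\le4\sqrt\beta+3\beta+2\beta<0.01 .
\]
The two exceptional events add at most $0.004$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Consider the first LPN source, so that $\phi=(1-2p)\chi_S$. Write $\E_x$ for the uniform average over $\X$.

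The top Fourier coefficient of the majority of $2j+1$ bits has absolute value $\binom{2j}j4^{-j}$, and its coefficients of even degree vanish (O'Donnell, 2014, Section 5.3). Take the majority of the coordinates in $S$, adding one constant input if $|S|$ is even, and negate it if necessary. This gives a halfspace $g$ with
\[
\E_x[g\phi]\ge\Delta:=\frac{1-2p}{2\sqrt n}.
\]

For setting i., let $\varepsilon=\lambda\Delta/8$. Let $T=\poly(n)$ bound the running time of the learner, and hence also its number of examples and the length of its output. By Hoeffding's inequality, each fixed $\pm1$-valued $h$ satisfies
\[
\big|\E_x[h\sin2\vartheta]-\lambda\E_x[h\phi]\big|\le\varepsilon
\]
except with probability $2\exp(-2^n\varepsilon^2/2)$. By a union bound, this holds with probability $1-o(1)$ simultaneously for $g$ and for all of the at most $2^{T+1}$ possible outputs.

On input $\psi^{\otimes T}$, the learner returns with probability at least $2/3$ a circuit $h$ such that $\E_x[h\sin2\vartheta]\ge\E_x[g\sin2\vartheta]-2\varepsilon$. So on input $\omega$, with probability at least $2/3-o(1)$, its output satisfies
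\begin{equation}\label{good}
\E_x[h\phi]\ge\Delta-4\varepsilon/\lambda=\Delta/2 .
\end{equation}
The event \eqref{good} depends only on $h$ and $\phi$. By Lemma \ref{lem:sim}, for large $n$ it still has probability at least $0.6$ when the input is simulated from LPN samples.

The distinguisher runs this simulation and stops the learner after $T$ steps. It then estimates the correlation of $h(x)$ with $b$ from $O(n/\Delta^2)$ fresh samples, and accepts if the estimate exceeds $\Delta/4$. For the first source it accepts with probability at least $0.6-o(1)$. For the second source the correlation is zero, and it accepts with probability $o(1)$.

For setting ii., take the random function $f(x)=b(x)$. Unless a point repeats, which has probability $o(1)$, polynomially many classical examples of $f$ are distributed exactly as LPN samples. The argument above then applies with $b$ in place of $\sin2\vartheta$ and with $\lambda=1$, and no simulation is needed.
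\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Aaronson, S. (2005). Ten semi-grand challenges for quantum computing theory. Online note.

Alman, J., Patel, S. and Servedio, R. (2026). Learning functions of halfspaces. arXiv:2603.08700.

Arunachalam, S. and de Wolf, R. (2018). Optimal quantum sample complexity of learning algorithms. \emph{J. Mach. Learn. Res.} 19.

Arunachalam, S. and Dutt, A. (2026). Tomography of quantum states with bounded extent. arXiv:2606.07425.

Arunachalam, S., Dutt, A., Gheorghiu, A. and de Oliveira, M. (2025). Learning depth-3 circuits via quantum agnostic boosting. arXiv:2509.14461.

Arunachalam, S., Grilo, A. and Sundaram, A. (2021). Quantum hardness of learning shallow classical circuits. \emph{SIAM J. Comput.} 50.

Bakshi, A., Bostanci, J., Kretschmer, W., Landau, Z., Li, J., Liu, A., O'Donnell, R. and Tang, E. (2025). Learning the closest product state. \emph{STOC}. arXiv:2411.04283.

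Brakerski, Z. and Shmueli, O. (2019). (Pseudo) random quantum states with binary phase. \emph{TCC}.

Bshouty, N. and Jackson, J. (1999). Learning DNF over the uniform distribution using a quantum example oracle. \emph{SIAM J. Comput.} 28.

Caro, M., Hinsche, M., Ioannou, M., Nietner, A. and Sweke, R. (2024). Classical verification of quantum learning. \emph{ITCS}.

Cedillo Vayson de Pradenne, C. and Cotler, J. (2026). Proper agnostic learning of matrix product states and tree tensor networks. arXiv:2609.30148.

Chatterjee, S. (2026). The quantum learning menagerie. arXiv:2602.01054.

Childs, A. and Wiebe, N. (2012). Hamiltonian simulation using linear combinations of unitary operations. \emph{Quantum Inf. Comput.} 12.

Cramer, M. et al. (2010). Efficient quantum state tomography. \emph{Nat. Commun.} 1.

Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C. and Zarifis, N. (2024). Agnostically learning multi-index models with queries. \emph{FOCS}.

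Feldman, V. (2010). Distribution-specific agnostic boosting. \emph{ICS}.

Gopalan, P., Hu, L., Kim, M., Reingold, O. and Wieder, U. (2023). Loss minimization through the lens of outcome indistinguishability. \emph{ITCS}.

Gopalan, P., Klivans, A. and Meka, R. (2012). Learning functions of halfspaces using prefix covers. \emph{COLT}.

Hajnal, A., Maass, W., Pudl\'ak, P., Szegedy, M. and Tur\'an, G. (1993). Threshold circuits of bounded depth. \emph{J. Comput. Syst. Sci.} 46.

Jackson, J. (1997). An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. \emph{J. Comput. Syst. Sci.} 55.

Ji, Z., Liu, Y.-K. and Song, F. (2018). Pseudorandom quantum states. \emph{CRYPTO}.

Kalai, A. and Kanade, V. (2009). Potential-based agnostic boosting. \emph{NIPS}.

Kalai, A., Klivans, A., Mansour, Y. and Servedio, R. (2008). Agnostically learning halfspaces. \emph{SIAM J. Comput.} 37.

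Kanade, V., Rocchetto, A. and Severini, S. (2019). Learning DNFs under product distributions via $\mu$-biased quantum Fourier sampling. \emph{Quantum Inf. Comput.} 19.

Kane, D. (2014). The average sensitivity of an intersection of half spaces. \emph{STOC}.

Klivans, A., O'Donnell, R. and Servedio, R. (2004). Learning intersections and thresholds of halfspaces. \emph{J. Comput. Syst. Sci.} 68.

Krivcenko, A., Nguyen, T. and de Wolf, R. (2026). Fast quantum algorithms for learning linear threshold functions. arXiv:2609.40331.

Kwapie\'n, S. and Pe\l czy\'nski, A. (1970). The main triangle projection in matrix spaces and its applications. \emph{Studia Math.} 34.

Nisan, N. (1993). The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}.

O'Donnell, R. (2014). \emph{Analysis of Boolean Functions}. Cambridge University Press.

Trevisan, L., Tulsiani, M. and Vadhan, S. (2009). Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{CCC}.

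Winter, A. (1999). Coding theorem and strong converse for quantum channels. \emph{IEEE Trans. Inf. Theory} 45.
\par}

\end{document}
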